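\documentclass[12pt,letterpaper]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
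\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[An averaging theorem for Hamiltonian evolution equations]
{An averaging theorem for periodic waves of Hamiltonian evolution
equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

The averaging theorem of classical mechanics says that the slow variables
of a system with one fast phase follow the averaged equations during a
number of oscillations of order $1/\eps$. For an evolution equation,
periodic orbits give way to periodic travelling waves, and the averaged
equations, found by Whitham \cite{Whitham} in 1965, form a system of
conservation laws for the parameters of the wave. That the solutions of a
Hamiltonian evolution equation really follow this system has been proved,
as far as we know, only in special cases.

Whitham's equations are the source of the theory of Hamiltonian operators
of hydrodynamic type, which Dubrovin and Novikov \cite{DN} introduced in
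order to describe them. The formal side of that theory is well understood.
In particular, by the Darboux theorem of Getzler \cite{Getzler}, a formal
dispersive deformation of such an operator may be brought to the constant
form $\eta\,\p_x$, with $\eta$ a non-degenerate symmetric matrix. We take a
Hamiltonian system in this form,
$$
\p_tu=\eta\,\p_x\frac{\delta H}{\delta u},\qquad
H=\int h(u,\eps u_x,\eps^2u_{xx},\dots)\,dx ,
$$
with any number of components and a density of any order satisfying the
Legendre condition, and prove an averaging theorem for its true solutions.
No integrability is assumed.

We show that a smooth solution of Whitham's equations describes true
solutions for as long as it runs through waves which are strongly stable in
the sense of Krein. This description withstands perturbations of the
initial data whose size is a fixed power of $\eps$; conversely, it cannot
do so if one of the initial waves is spectrally unstable. An analytic
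solution of Whitham's equations describes true solutions on an interval of
time independent of $\eps$, with no hypothesis of stability at all. It does
so on its whole interval of definition if it is strictly hyperbolic and the
waves are spectrally stable.

The hypothesis of strong stability can be verified. It holds for every
cnoidal wave of the KdV equation, and it is an open condition on the wave
and on the Hamiltonian. Hence every equation
$u_t+f(u)_x+\eps^2u_{xxx}=0$ with $f$ nonlinear has a non-empty open set of
waves whose smooth modulations are governed by Whitham's equations.

For integrable equations, Whitham's equations have been derived by inverse
scattering (Lax and Levermore \cite{LL}; Deift, Venakides and Zhou
\cite{DVZ}). They have also been justified for the plane waves of nonlinear
Schr\"odinger equations, where a symmetry removes the fast phase
\cite{Grenier,DS,BKZ}. For general waves, they are known to give the
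spectrum of the linearized equation near the origin \cite{Serre,JZ,BNR},
and for the KdV equation its behaviour at large times \cite{Rodrigues}. The
closest precedent that we know is the work of Lebeau \cite{Lebeau} on a
nonlinear wave equation with analytic data. He bounds the terms of the
formal expansion by factorials and studies its instability; our short-time
statement and our converse extend these ideas. The main novelty here is the
stability theory, which reaches smooth data and the whole lifespan of the
averaged solution.

The proof has three ingredients:
\begin{enumerate}
\item an extension of the linearized equation by the local wavenumber, in
which the Jordan block caused by translation invariance is replaced by the
matrix of Whitham's equations;
\item a positive energy for this extension, which differs from the Hessian
of the Hamiltonian by a smoothing operator;
\item formal modulated waves, with factorial bounds in the analytic case.
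\end{enumerate}
Section 1 recalls Whitham's equations. The first two ingredients occupy
Section 2, and the third Section 4; examples are given in Section 3. The
theorem is stated in Section 5, and Section 6 contains its proof.

We treat waves with one phase, with periodic boundary conditions and
prepared initial data. The edges of a dispersive shock, where the waves
degenerate, are not covered.

We write $a\lesssim b$ for $a\le Cb$ with $C$ independent of $\eps$. The
average of a function of period $1$ in $\theta$ is denoted by $\av{f}$, and
the Hermitian product of $L^2$ by $(f,g)$. Adjoints refer to this product.

\section{Periodic waves and the Whitham equations}

We begin by describing the equations which we study, and Whitham's
averaging procedure for them.

\subsection{Hamiltonian systems}
Let $\eta$ be a non-degenerate real symmetric $n\times n$ matrix. Fix
integers $m_1,\dots,m_n\ge0$ and $m\ge1$ such that $\eta^{ab}=0$ unless
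$m_a+m_b=m$, and put $\nu=m+1$. Let $h$ be a smooth function on an open
subset of the space with coordinates $u^a_j$, $0\le j\le m_a$. We impose
the \emph{Legendre condition}: the matrix
$\p^2h/\p u^a_{m_a}\p u^b_{m_b}$ is positive definite. Let $\p$ be the total
derivative, $\p u_j=u_{j+1}$, and let
$E_a=\sum_j(-\p)^j\,\p h/\p u^a_j$. Our equation is
\begin{equation}\label{pde}
\p_tu=\eta\,\p_xE ,\qquad u_j=(\eps\p_x)^ju .
\end{equation}
Conservation of momentum is expressed by the identity
$u\cdot\p E=\p\Sigma$, where
$$
\Sigma=u\cdot E-h+\sum_a\sum_{1\le i\le j\le m_a}
u^a_i\,(-\p)^{j-i}\frac{\p h}{\p u^a_j} .
$$

The generalized KdV equations have $n=\eta=m_1=1$ and
$h=\half u_1^2-F(u)$. The Euler--Korteweg equations, which include the
nonlinear Schr\"odinger equations in hydrodynamic variables, have
$u=(\rho,w)$, $(m_1,m_2)=(1,0)$, $\eta$ antidiagonal, and
$h=\half\rho w^2+F(\rho)+\half K(\rho)\rho_1^2$ with $\rho,K>0$.

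On a circle of length at least $1$, let $X^s=\bigoplus_aH^{s+m_a}$, with
norm $\|\cdot\|_s$. Let $L$ be the Hessian of a functional whose density
satisfies the Legendre condition. We may add to $L$ a multiple of
$\eta^{-1}$, which is of lower order because $m\ge1$. Then
\begin{equation}\label{garding}
(Lv,v)\ge c\|v\|_0^2-C\|v\|_{-1}^2 .
\end{equation}
The condition on $\eta$ shows that $\eta\p L$ maps $X^{s+\nu}$ to $X^s$.
Applying \eqref{garding} to $(1-\p^2)^{(s+\nu)/2}v$, we obtain the elliptic
estimate
\begin{equation}\label{elliptic}
\|v\|_{s+\nu}\lesssim\|\eta\p Lv\|_s+\|v\|_{s+\nu-1} .
\end{equation}
The constants depend on the constant in the Legendre condition and on
bounds for finitely many derivatives of the coefficients, but not on the
length of the circle. Since $L$ and $\p$ are Fredholm of index $0$, so is
$\eta\p L$.

\subsection{Functions of two scales}
Let $Y=(U,k,\om)$, where $U(x,t,\theta)$ has period $1$ in $\theta$, and
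$k$ and $\om$ are functions of $(x,t)$. Put $D=k\p_\theta+\eps\p_x$,
evaluate $E$ and $\Sigma$ at $u_j=D^jU$, and define
\begin{gather*}
R(Y)=\eps\p_tU-\om\p_\theta U-\eta DE ,\\
P(Y)=\bigl(k,\av{U},\av{\half U\cdot\eta^{-1}U}\bigr),\qquad
G(Y)=\bigl(\om,-\eta\av{E},-\av{\Sigma}\bigr) .
\end{gather*}
If $k=\p_x\phi$ and $\om=-\p_t\phi$, then for each constant $\theta_0$ the
function $u=U(x,t,\phi/\eps+\theta_0)$ satisfies
\begin{equation}\label{restrict}
\eps(\p_tu-\eta\,\p_xE)=R(Y)\big|_{\theta=\phi/\eps+\theta_0} .
\end{equation}
Since $D$ is a derivation, $U\cdot DE=D\Sigma$. Hence, for every $Y$,
\begin{equation}\label{average}
\eps(\p_tP+\p_xG)=
\bigl(\eps(\p_tk+\p_x\om),\ \av{R},\ \av{\eta^{-1}U\cdot R}\bigr) .
\end{equation}
A superscript $0$, as in $R^0$ or $G^0$, means that $\eps$ has been set to
zero. The resulting maps act pointwise in $(x,t)$.

\subsection{The Whitham equations}
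A \emph{wave} is a smooth solution $Y=(U,k,\om)$ of $R^0(Y)=0$ which does
not depend on $(x,t)$, with $k>0$ and $U$ not constant. Thus
$U((kx-\om t)/\eps)$ solves \eqref{pde}. In the frame of the wave, the
linearized equation is $\eps\p_tw=Aw$, where
$$
A=\eta\,\p_\theta L ,\qquad L=k\,E'(U)+\om\,\eta^{-1} .
$$
Let $\CZ\cong\R^{n+1}$ be the span of the constant vectors and of
$\eta^{-1}U$. The function $U'=\p_\theta U$ is orthogonal to $\CZ$, and
$LU'=0$.

\begin{definition}
A wave is \emph{non-degenerate} if the only periodic functions $v$ such
that $v\perp\CZ$ and $Lv\in\CZ$ are the multiples of $U'$.
\end{definition}

This says that $U$ is, up to translation, a non-degenerate critical point
of the energy $\av{h}$ at fixed $P$. Given a wave $Y_0=(U_0,k_0,\om_0)$ and
a multiplier $\mu$ in its space $\CZ$, put
$$
F(Y,\mu)=\bigl(R(Y)+\mu,\ \av{U_0'\cdot U},\ P(Y)\bigr) .
$$

\begin{lemma}\label{iso}
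If $Y_0$ is non-degenerate, the differential of $F^0$ at $(Y_0,0)$ is an
isomorphism from $X^{s+\nu}\oplus\R^2\oplus\CZ$ to
$X^s\oplus\R\oplus\R^{n+2}$.
\end{lemma}
\begin{proof}
The differential has index $0$, so it suffices to consider an element
$(\delta Y,\delta\mu)$ of its kernel. Differentiating \eqref{average} with
$\eps=0$, we see that the range of $dR^0$ is orthogonal to $\CZ$. Hence
$\delta\mu=0$. The equation $dP=0$ gives $\delta k=0$ and
$\delta U\perp\CZ$. We are left with $A\,\delta U+\delta\om\,U_0'=0$, which
implies $L\,\delta U\in\CZ$. Thus $\delta U$ is a multiple of $U_0'$. Being
orthogonal to $U_0'$, it vanishes, and then so does $\delta\om$.
\end{proof}

For $Y$ near $Y_0$, the equation $R^0(Y)+\mu=0$ forces $\mu=0$, again by
\eqref{average}. The implicit function theorem now shows that the waves
near $Y_0$, up to translation, are parametrized by $P\in\R^{n+2}$. In
particular $G^0$ is locally a function of $P$. We call $W=dG^0/dP$ the
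\emph{Whitham matrix}.

\begin{definition}
Let $\T$ be a circle. A \emph{modulation} is a smooth family
$Y_0=(U_0,k_0,\om_0)$ of non-degenerate waves, parametrized by
$(x,t)\in\T\times[0,T]$, which satisfies the \emph{Whitham equations}
\begin{equation}\label{whitham}
\p_tP(Y_0)+\p_xG^0(Y_0)=0 .
\end{equation}
It is \emph{strictly hyperbolic} if $W$ has distinct real eigenvalues
everywhere, and \emph{analytic} if $h$ and $Y_0$ are real analytic.
\end{definition}

The system \eqref{whitham} is itself Hamiltonian, for the hydrodynamic
operator whose metric is the sum of $\eta$ and a hyperbolic plane
\cite{DN,BMR}; we will not need this fact.

\section{The Bloch spectrum and its symmetrizers}

In this section we study the linearized equation at an unmodulated wave.
Functions are complex valued, and have period $1$ in $\theta$.

\subsection{Bloch operators}
For $\xi\in\R$, let $L_\xi$ and $A_\xi$ be the operators obtained from $L$
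and $A$ on replacing $\p_\theta$ by $\p_\theta+i\xi$. The energy
$(L_\xi v,v)$ is conserved:
$$
L_\xi A_\xi+A_\xi^*L_\xi=0 .
$$
It is not positive in general, but it fails to be so only on finitely many
modes. We call a Hermitian form \emph{coercive} if it is bounded below by a
positive multiple of the square of the norm.

\begin{lemma}\label{high}
The operator $A_\xi$ on $X^0$ has compact resolvent. Let $\Pi_\rho$ be its
Riesz projection for the eigenvalues with $|\lambda|<\rho$. If $\rho$ is
large, $L_\xi$ is coercive on $\ker\Pi_\rho$.
\end{lemma}
\begin{proof}
By \eqref{garding}, there is a multiple $K$ of the projection onto finitely
many Fourier modes such that $L_\xi+K$ is coercive. Use it as the scalar
product of $X^0$. Then $A^\sharp=\eta(\p_\theta+i\xi)(L_\xi+K)$, with domain
$X^\nu$, is skew-adjoint by elliptic regularity, and $A_\xi-A^\sharp$ is
bounded. By \eqref{elliptic} and the minimax principle, $A^\sharp$ has
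compact resolvent, and $O(\rho^{1/\nu})$ eigenvalues of modulus less than
$\rho$. As $\nu\ge2$, there are circles $|\lambda|=\rho_j\to\infty$ whose
distance from its spectrum tends to infinity. On these circles, the
resolvent of $A_\xi$ exists and tends to zero.

If $v$ lies in every $\ker\Pi_\rho$, the function $(\lambda-A_\xi)^{-1}v$ is
entire, so it vanishes by the maximum principle, and $v=0$. It follows that
unit vectors $v_\rho\in\ker\Pi_\rho$ tend weakly to $0$ as $\rho\to\infty$.
Thus $\|v_\rho\|_{-1}\to0$, and the lemma follows from \eqref{garding}.
\end{proof}

By elliptic regularity, Riesz projections of finite rank are smoothing
operators, and as such they depend smoothly on the wave and on $\xi$. The
conclusion of the lemma therefore holds locally uniformly, and the
eigenvalues outside a large disc are imaginary. It follows that the
\emph{growth rate}
$$
\Gamma=\max\{\Re\lambda\mid\lambda\in\operatorname{spec}A_\xi,\ \xi\in\R\}\ge0
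$$
exists, and is a continuous function of the wave. For $\xi\notin2\pi\Z$, the
operator $\eta(\p_\theta+i\xi)$ conjugates $-A_\xi^*$ into $A_\xi$. Hence the
spectrum is symmetric under $\lambda\mapsto-\bar\lambda$; by continuity,
this is so for all $\xi$.

\begin{definition}
A wave is \emph{spectrally stable} if $\Gamma=0$. It is \emph{strongly
stable} if it is non-degenerate and spectrally stable, and in addition
\begin{enumerate}
\item the Whitham matrix has distinct real eigenvalues;
\item $L_\xi$ is definite on the generalized eigenspace of each multiple
eigenvalue $\lambda$ of $A_\xi$, except when $\lambda=0$ and
$\xi\in2\pi\Z$.
\end{enumerate}
\end{definition}

Condition (2) is Krein's condition that modes of opposite energy do not
collide.

\subsection{Separating the phase}
At $\xi=0$, the translation mode $\Phi_0=U'/k$ usually lies in a Jordan
block, so that no positive energy is conserved. As in the theory of
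dissipative wave trains \cite{DSSS}, we write a perturbation as
$w=\psi\Phi_0+v$, and take as unknowns $v$ and the derivative
$\kappa=i\xi\psi$ of the phase $\psi$. We fix this decomposition by an
evolution equation for $\psi$.

Choose a smooth real periodic function $\ell$, depending smoothly on the
wave, such that $\av{\ell\cdot\Phi_0}=1$. Choose real even functions
$\chi,\chi_1\in C_c^\infty(-\pi,\pi)$, with $\chi=1$ near $0$ and $\chi_1=1$
on the support of $\chi$. For $|\xi|\le\pi$, define an operator on
$\C\oplus X^0$ by
\begin{equation}\label{extended}
\begin{gathered}
\hat A_\xi(\kappa,v)=\Bigl(i\xi b,\ A_\xi v+\chi_1(\xi)\Bigl(
\kappa\,\frac{A_\xi\Phi_0}{i\xi}-b\,\Phi_0\Bigr)\Bigr) ,\\
b=\chi(\xi)\av{\ell\cdot v}-\frac{1-\chi(\xi)}{i\xi}\,\kappa .
\end{gathered}
\end{equation}
It is smooth in $\xi$, since $A_0\Phi_0=0$. For $\xi\ne0$, put
$\psi=\kappa/i\xi$ and $w=v+\chi_1\psi\Phi_0$. In these variables, the flow
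of $\hat A_\xi$ reads
\begin{equation}\label{triangular}
\dot w=A_\xi w ,\qquad \dot\psi=b=\chi\av{\ell\cdot w}-\psi .
\end{equation}
Thus the spectrum of $\hat A_\xi$ is that of $A_\xi$, together with $-1$.

The next proposition is a form, adapted to $\hat A_\xi$, of the known
relation between the Whitham matrix and the spectrum \cite{Serre,JZ,BNR}.

\begin{proposition}\label{block}
For a non-degenerate wave, $0$ is a semisimple eigenvalue of $\hat A_0$, of
multiplicity $n+2$. For small $\xi$, the restriction of $\hat A_\xi$ to the
spectral subspace of the eigenvalues near $0$ is represented, in a smooth
basis, by a matrix $i\xi M_\xi$. Here $M_\xi$ is smooth in $\xi$ and in the
wave, and $M_0=\om-kW$.
\end{proposition}
\begin{proof}
To $(\kappa,v)$, associate the variation
$$
\delta Y=(\delta U,\delta k,\delta\om)
=(kv,\ k\kappa,\ \om\kappa-\av{\ell\cdot v}) .
$$
Set $\eps=1$, let $e=e^{i\xi(kx-\om t)}$ with $\xi$ small, and let
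$(\kappa,v)$ evolve by $\hat A_\xi$. We claim that $e\,\delta Y$ solves the
linearization at $Y$ of the equations $R=0$, $\p_tk+\p_x\om=0$. If
$\xi\ne0$, it is the variation induced by $\delta\phi=\psi e$ and
$\delta U=kve$. The corresponding variation of $U(x,t,\phi+\theta_0)$ is
$kwe$, which solves the linearization of \eqref{pde} for every $\theta_0$,
by \eqref{triangular}. The claim follows from \eqref{restrict}, and extends
to $\xi=0$ by continuity.

Taking $\xi=0$, we see that $(\kappa,v)$ lies in the kernel of $\hat A_0$
exactly when $dR^0(\delta Y)=0$. The variations $\delta Y$ of the above form
make up the hyperplane $k\,\delta\om=\om\,\delta k-\av{\ell\cdot\delta U}$,
which does not contain the translation $(U',0,0)$. By Lemma \ref{iso}, the
map $\CP(\kappa,v)=dP(\delta Y)$ is therefore an isomorphism from
$\ker\hat A_0$ to $\C^{n+2}$.

Write the variation of $G$ as $e\,\CG_\xi(\kappa,v)$. The map $\CG_\xi$ is
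polynomial in $\xi$, and $\CG_0=W\CP$ on $\ker\hat A_0$. The linearization of
\eqref{average} gives
$$
\CP\hat A_\xi=i\xi(\om\CP-k\CG_\xi) .
$$
In particular $\CP$ vanishes on the range of $\hat A_0$, which therefore
meets the kernel only in $0$. Thus the eigenvalue $0$ is semisimple. For
small $\xi$, the map $\CP$ identifies the spectral subspace with $\C^{n+2}$,
and the last formula gives $M_\xi=\om-k\CG_\xi\CP^{-1}$.
\end{proof}

\subsection{Symmetrizers}
Fix a smooth family of non-degenerate waves, parametrized by a compact
manifold $B$, possibly with boundary. A \emph{symbol} is a smooth function
$S$ on $B\times\R$, with values in the bounded operators between two given
Sobolev spaces, such that
$$
S_{\xi+2\pi}=e^{-2\pi i\theta}S_\xi e^{2\pi i\theta} .
$$
It is \emph{smoothing} if it is a symbol between any two Sobolev spaces.

We regard $\C$ as the space of constants in $L^2(\R/\Z)$, and extend
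$\hat A_\xi$ to $L^2\oplus X^0$ by letting it act as $-1$ on the functions
$\kappa$ of average zero. Near $\xi=\pm\pi$ it equals $(-1)\oplus A_\xi$.
Hence it extends to a symbol $\hat A$, which differs from $(-1)\oplus A$ by
a smoothing symbol.

\begin{proposition}\label{symmetrizer}
\textup{(1)} If $\gamma>\Gamma$ on $B$, there is a Hermitian symbol $S$ such
that $S-L$ is smoothing, and both $S$ and $2\gamma S-SA-A^*S$ are coercive
on $X^0$.

\textup{(2)} If the waves of $B$ are strongly stable, there is a Hermitian
symbol $\hat S$, coercive on $L^2\oplus X^0$, such that $\hat S-(1\oplus L)$
is smoothing and
$$
\hat S\hat A+\hat A^*\hat S=-2\pi_0^*\pi_0 ,
$$
where $\pi_0$ is the Riesz projection of $\hat A$ at $-1$.
\end{proposition}
\begin{proof}
The conditions are convex. Using a partition of unity on
$B\times\R/2\pi\Z$, we need only construct the symbols near a given wave and
a given $\xi\in[-\pi,\pi]$.

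1) Take $\Pi=\Pi_\rho$ as in Lemma \ref{high}. Its range is
finite-dimensional, and carries a scalar product $S_0$ such that
$S_0A+A^*S_0<2\gamma S_0$. Then $S=(1-\Pi)^*L(1-\Pi)+\Pi^*S_0\Pi$ has the
required properties at the given point. Keep the smoothing operator $K=S-L$
fixed. Since $SA+A^*S=KA+A^*K$, the properties persist nearby.

2) For $\xi\ne0$, let $\hat L_\xi$ be the form $(L_\xi w,w)$ on
$\C\oplus X^0$, where $w=v+\chi_1\kappa\Phi_0/i\xi$. It is conserved by
$\hat A_\xi$. It extends smoothly to $\xi=0$, because $L_0\Phi_0=0$ and
because $(L_\xi\Phi_0,\Phi_0)$ is an even function of $\xi$.

We compare the spectral subspaces of $\hat A_\xi$ and $A_\xi$ for a part of
the spectrum which is finite or cofinite, does not contain $-1$, and does
not contain $0$ if $\xi=0$. For $\xi\ne0$, the map $(\kappa,v)\mapsto w$ is
an isomorphism between them, by \eqref{triangular}. For $\xi=0$, the
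subspace of $\hat A_0$ lies in $\{\kappa=0\}$, where
$\hat A_0v=A_0v-\av{\ell\cdot v}\Phi_0$. The operators $\hat A_0$ and $A_0$
preserve the line $\C\Phi_0$, with eigenvalues $-1$ and $0$, and agree on
$X^0/\C\Phi_0$. Thus both subspaces project isomorphically onto the same
subspace of this quotient, to which the form $L_0$ descends. In either case
we obtain an isomorphism which intertwines the operators and carries
$\hat L_\xi$ to $L_\xi$.

It follows that, near the given point, $\C\oplus X^0$ is the direct sum of
finitely many $\hat A$-invariant subspaces, with smooth projections
$\pi_j$, of the following kinds:
\begin{enumerate}
\item[(a)] one line on which $\hat A=-1$, with $j=0$;
\item[(b)] one subspace of finite codimension on which $\hat L$ is coercive,
given by Lemma \ref{high};
\item[(c)] finite-dimensional subspaces on which $\hat L$ is definite, coming
from the multiple eigenvalues;
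\item[(d)] lines on which $\hat A$ is imaginary.
\end{enumerate}
The lines (d) come from the simple eigenvalues and, near $\xi=0$, from the
eigenvectors of $M_\xi$. These eigenvectors are smooth because the
eigenvalues of $M_0$ are distinct.

Add to (a) the functions $\kappa$ of average zero. Put
$\hat S=\sum_j\pi_j^*S_j\pi_j$, where $S_j$ is the positive one of
$\pm\hat L$ in cases (b) and (c), and $S_j=1$ in cases (a) and (d). This
form is coercive, and only (a) contributes to
$\hat S\hat A+\hat A^*\hat S$. Modulo smoothing operators, the projections
(a) and (b) are $1\oplus0$ and $0\oplus1$, the others vanish, and
$\hat L=0\oplus L$. Hence $\hat S-(1\oplus L)$ is smoothing.
\end{proof}

\section{Examples of strongly stable waves}

We now show that strongly stable waves exist, first for the KdV equation
and then for equations which need not be integrable.

\subsection{Cnoidal waves}
Let $U$ be a wave of least period $1$ for $\eta=1$ and $h=u^3+\half u_1^2$.
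We use the following classical facts; see Bottman and Deconinck \cite{BD},
who deduce spectral stability from them.

The operator $-k^2\p_\theta^2+U$ on the line has spectrum
$[e_1,e_2]\cup[e_3,\infty)$. To each point $(\zeta,\sigma)$ of the curve
$\sigma^2=Q(\zeta)=\prod_j(\zeta-e_j)$ corresponds a Bloch solution with
eigenvalue $\zeta$ and multiplier $e^{ip}$. The function $e^{ip}$ is
holomorphic on the curve, equals $\pm1$ where $\sigma=0$, and has modulus
$1$ exactly above the spectrum. Moreover,
$$
dp=C_1\frac{(\zeta-\zeta_*)\,d\zeta}{\sigma},\qquad
\int_{e_2}^{e_3}dp=0,\qquad\int_{e_1}^{e_2}|dp|=\pi ,
$$
with $C_1>0$ and $e_2<\zeta_*<e_3$. The derivative $w$ of the square of the
Bloch solution satisfies $Aw=iC_2\sigma w$, with $C_2$ real and non-zero.

\begin{proposition}\label{cnoidal}
Every such wave is strongly stable. In fact, all eigenvalues of $A_\xi$ are
simple, except for $\lambda=0$ when $\xi\in2\pi\Z$.
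\end{proposition}
\begin{proof}
For $\sigma\ge0$ with $\sigma^2\le\max_{[e_1,e_2]}Q$, let
$\zeta_1\le\zeta_2<\zeta_3$ be the roots of $Q=\sigma^2$, and let
$p_j(\sigma)$ be the increment of $p$ from $(e_j,0)$ to $(\zeta_j,\sigma)$.
While $\zeta_1<\zeta_2$, we have $p_j'=2C_1(\zeta_j-\zeta_*)/Q'(\zeta_j)$. We
claim that
\begin{equation}\label{order}
p_1'<0<p_3'<p_2' .
\end{equation}
Only the last inequality needs proof. With $a=\zeta_2-\zeta_1$ and
$b=\zeta_3-\zeta_1$, it reads $\zeta_*>\zeta_1+2ab/(a+b)$. Translate $\zeta$
so that $Q=\zeta^3-q\zeta+\text{const}$, where $q>0$. The right-hand side
then equals $-\zeta_1+2q/(3\zeta_1)$. This decreases as $\sigma$ increases,
since $\zeta_1$ is negative and increasing. So we may take $\sigma=0$. Then
$\zeta_*-e_1$ is the mean of $r$ for the measure
$dr/\sqrt{r(r-a)(b-r)}$ on $[a,b]$. This measure is invariant under
$r\mapsto ab/r$, so the mean is at least $\sqrt{ab}>2ab/(a+b)$. This proves
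\eqref{order}.

We have $p_2-p_1\le\pi$, with equality only if $\zeta_1=\zeta_2$. For larger
$\sigma$ there is only one real root, and negative $\sigma$ is treated by
symmetry. Hence distinct points above the spectrum with the same
$\sigma\ne0$ have distinct values of $e^{2ip}$.

The equation $Aw=iC_2\sigma w$ has order three. For small real $\sigma\ne0$
we have found three distinct multipliers, so the characteristic polynomial
of its monodromy is $\prod_j(\mu-e^{2ip(\zeta_j,\sigma)})$. By analyticity,
this holds for all $\sigma$. The multiplicity of an eigenvalue of $A_\xi$ is
the order of vanishing in $\sigma$ of this polynomial at $\mu=e^{i\xi}$
\cite{Gardner}. Thus the eigenvalues, with multiplicity, are the values of
$iC_2\sigma$ at the zeros of $e^{2ip}-e^{i\xi}$ on the curve. These zeros lie
above the spectrum, where $\sigma$ is real and $dp\ne0$. We conclude that
all eigenvalues are imaginary and simple, except that $0$ is a triple
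eigenvalue when $\xi\in2\pi\Z$.

Suppose that $v$ is real, that $v\perp\CZ$ and $Lv\in\CZ$, and that $v$ is
not a multiple of $U'$. Then $A_0^2v=0$. The functions $1$, $U$ and
$\p_\theta^{-1}v$ are independent and lie in the generalized kernel of
$A_0^*=-L\p_\theta$, so they span it. As $v$ is orthogonal to all three,
$v=0$, a contradiction. Thus the wave is non-degenerate.

Finally, the small eigenvalues of $A_\xi$ are given by $\xi=2p_j(\sigma)$.
By Proposition \ref{block}, the eigenvalues of $\om-kW$ are
$C_2/(2p_j'(0))$, which are distinct by \eqref{order}. (This last fact is
known; see Levermore \cite{Levermore}.)
\end{proof}

\subsection{Equations which are not integrable}

\begin{lemma}\label{open}
Strong stability is an open condition in any smooth family of densities $h$
and waves.
\end{lemma}
\begin{proof}
Non-degeneracy is open, by Lemma \ref{iso}. By compactness, we may work near
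a given $\xi$. The form $L_\xi$ remains definite on the subspace of Lemma
\ref{high}, and on the spectral subspaces issuing from the multiple
eigenvalues in condition (2). The eigenvalues belonging to these subspaces
are therefore imaginary and satisfy (2). A simple eigenvalue remains simple,
and remains imaginary by the symmetry $\lambda\mapsto-\bar\lambda$. For the
same reason, the eigenvalues of $M_\xi$ remain simple and real near $\xi=0$.
\end{proof}

\begin{proposition}\label{examples}
Let $n=m_1=1$, and suppose that $\p_u^3h(\bar u,0)\ne0$. Then there are
non-empty open sets of strongly stable waves arbitrarily close to the
constant $\bar u$.
\end{proposition}
\begin{proof}
Remove from $h$ its part linear in $u_1$, which is a total derivative, and
the quadratic Taylor polynomial of $h(u,0)$ at $\bar u$, which only shifts
$\om$. The density
$$
h_a(u,u_1)=a^{-6}h(\bar u+a^2u,a^3u_1)
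$$
is then smooth in $a$. At $a=0$ it has the form $\alpha u^3+\beta u_1^2$,
with $\alpha\ne0$ and $\beta>0$, which gives the KdV equation up to scaling.
By Lemmas \ref{iso} and \ref{open} and Proposition \ref{cnoidal}, any compact
set of cnoidal waves deforms to strongly stable waves of $h_a$ for small
$a>0$. The substitution $(U,k,\om)\mapsto(\bar u+a^2U,ak,a^3\om)$ turns these
into waves of $h$, and multiplies $L$ by $a^3$.
\end{proof}

\section{Formal modulated waves}

We next extend a modulation to a formal solution of \eqref{pde}. Expansions
of this kind go back to Luke \cite{Luke} and to Dobrokhotov and Maslov
\cite{DM}. The norms which we use in the analytic case combine those of
Nagumo with those of Boutet de Monvel and Kr\'ee \cite{BK}.

In this section the modulation is strictly hyperbolic or analytic. Estimates
for functions of $(x,t,\theta)$ are understood to include their derivatives
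up to any order fixed in advance.

\subsection{The linearized Whitham equations}
Consider the problem
\begin{equation}\label{slow}
\p_tQ+\p_x(WQ)=\p_xg ,\qquad Q|_{t=0}=0 .
\end{equation}
If the modulation is strictly hyperbolic, it has a unique smooth solution on
$[0,T]$, and we put $T_0=T$. Otherwise, $T_0>0$ is given by the following
lemma.

\begin{lemma}\label{ck}
Let the modulation be analytic. There is an arbitrarily thin complex
neighbourhood $\Omega=\{d>0\}$ of $\T\times[0,T_0]$, with $d$ Lipschitz, which
has the following property. Put $|f|_j=\sup_\Omega d^j|f|$. For holomorphic
$g$, the problem \eqref{slow} has a holomorphic solution with
$|Q|_j\le C|g|_j$, where $C$ is independent of $j\ge1$.
\end{lemma}
\begin{proof}
Cauchy's inequality, on discs of radius proportional to $d/(j+2)$, gives
Nagumo's estimates
\begin{equation}\label{nagumo}
|\p_xf|_{j+1}\le C(j+1)|f|_j ,\qquad |\p_tf|_{j+1}\le C(j+1)|f|_j .
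\end{equation}

In general, take $d=\sigma-|\Im x|-K|t|$ and $T_0<\min(T,\sigma/K)$, with
$\sigma$ small. The first constant in \eqref{nagumo} does not depend on $K$,
and $|\int_0^tf\,dt|_j\le|f|_{j+1}/(Kj)$. So $\int_0^t\p_x$ has norm $O(1/K)$
for $|\cdot|_j$, uniformly in $j$. For large $K$, we solve \eqref{slow} by a
Neumann series.

In the strictly hyperbolic case, diagonalize $W$, on a double cover of $\T$
if necessary. The system takes the form
$(\p_t+\lambda_i\p_x)Q_i=(NQ)_i+f_i$, where $N$ is a bounded holomorphic
matrix and $|f|_{j+1}\le C(j+1)|g|_j$. Take $T'$ slightly larger than $T$,
put $t_\pm=\max(\pm\Re t,0)$, and let
$$
d=\sigma\bigl(e^{-Kt_+}-e^{-KT'}\bigr)-K(t_-+|\Im t|)-|\Im x| .
$$
From a point of $\Omega$, follow the complex characteristic
$dx/dt=\lambda_i$ while the time moves at unit speed from $t$ to $\Re t$,
and then to $0$. For real positive times we have
$|\Im\lambda_i|\le C|\Im x|\le C\sigma e^{-Kt}$; elsewhere we use
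$|\lambda_i|\le C$. If $K>C$, it follows that $d$ increases along the path at
a rate bounded below by some $a>0$. Hence the path stays in $\Omega$.

Integration along these paths inverts $\p_t+\lambda_i\p_x$ on holomorphic
functions, with zero initial value. The resulting operator $I$ satisfies
$|If|_j\le|f|_{j+1}/(aj)$. Since $d$ increases along the paths, $IN$ is a
Volterra operator, whose $r$th power has norm at most $C^r/r!$ for every
$|\cdot|_j$. The solution is $Q=\sum_r(IN)^rIf$.
\end{proof}

\subsection{The expansion}

\begin{proposition}\label{formal}
There is a formal series $Y=\sum_j\eps^jY_j$, with smooth coefficients
$Y_j=(U_j,k_j,\om_j)$ on $\T\times[0,T_0]$ and with leading term the given
modulation, such that
$$
R(Y)=0,\qquad\p_tk+\p_x\om=0,\qquad P(Y)=P(Y_0)\ \text{ at }t=0 .
$$
If the modulation is analytic, then $|Y_j|\le C^{j+1}j!$.
\end{proposition}
\begin{proof}
We look for series $Z=(Y-Y_0,\mu)$ and $Q$, without constant term, such that
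\begin{equation}\label{system}
F(Y,\mu)=(0,0,P(Y_0)+Q),\qquad\p_tP(Y)+\p_xG(Y)=0,\qquad Q|_{t=0}=0 .
\end{equation}
These equations imply $R(Y)=0$. Indeed, the first non-zero coefficient of
$R(Y)=-\mu$ would lie in $\CZ$, and would be orthogonal to $\CZ$ by
\eqref{average}.

Write
$$
F(Y,\mu)=F^0(Y_0,0)+dF^0Z+\CN(Z),\qquad G(Y)=G^0(Y_0)+dG^0Z+\CM(Z) .
$$
Let $\CK$ be the inverse of $dF^0$, given by Lemma \ref{iso}. By the
definition of $W$, we have $dG^0\CK(0,0,Q)=WQ$. In view of \eqref{whitham},
the system \eqref{system} says that
\begin{equation}\label{fixed}
Z=\CK\bigl((0,0,Q)-\CN(Z)\bigr) ,
\end{equation}
where $Q$ solves \eqref{slow} with $g=dG^0\CK\CN(Z)-\CM(Z)$. The series
$\CN(Z)$ and $\CM(Z)$ have no constant term, and their coefficients of
$\eps^j$ involve only the $Z_i$ with $i<j$. Thus \eqref{fixed} determines $Z$
recursively.

Now let the modulation be analytic, and fix a large $s$. For series whose
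coefficients are holomorphic on $\Omega$, with values in a Sobolev space of
functions of $\theta$, put
$$
\Bigl\|\sum_j\eps^jf_j\Bigr\|=\sum_j\frac{\alpha^j}{j!}\,|f_j|_j ,
$$
where $\alpha>0$ is small. If the Sobolev space is an algebra, these series
form a Banach algebra, since $i!\,j!\le(i+j)!$. By \eqref{nagumo}, the
operators $\eps\p_x$ and $\eps\p_t$ have norm $O(\alpha)$.

The derivatives of $h$ may be expanded in convergent Taylor series around
the jet of $U_0$. Hence $F$ and $G$ are bounded holomorphic functions of $Z$
on a ball independent of $\alpha$, between the spaces of series modelled on
those of Lemma \ref{iso}. On this ball they differ from $F^0$ and $G^0$ by
$O(\alpha)$. On a ball of small radius $\rho$, the maps $\CN$ and $\CM$ are
therefore $O(\alpha+\rho^2)$, with Lipschitz constants $O(\alpha+\rho)$. The
operator $\CK$ is bounded uniformly in $\alpha$, and so is the map
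$g\mapsto Q$, by Lemma \ref{ck}. For $\alpha\ll\rho\ll1$, the right-hand side
of \eqref{fixed} is thus a contraction. Its fixed point is the formal
solution, and so $|Y_j|_j\le\rho\,\alpha^{-j}j!$ for $j\ge1$. Cauchy's
inequality gives the bounds on derivatives at real points.
\end{proof}

\subsection{Approximate solutions}
Rescaling $x$, $t$ and $\eps$ by a common factor, we may assume that
$\int_\T k_0\,dx=1$. From now on $1/\eps$ is a large integer, the number of
oscillations around the circle. Let $\phi_0$ satisfy
$d\phi_0=k_0\,dx-\om_0\,dt$, and let $\phi_j=-\int_0^t\om_j\,dt$ for $j\ge1$.
Then $\p_x\phi_j=k_j$, because $k_j$ vanishes at $t=0$. Denote by
$Y^J=(U^J,k^J,\om^J)$ and $\phi^J$ the sums of the series up to the term
$\eps^J$, and put
$$
u^J(x,t)=U^J(x,t,\phi^J/\eps) .
$$
It is convenient to write $u^J=V(x,t,\phi_0/\eps)$, where
\begin{equation}\label{V}
V=U^J\bigl(x,t,\theta+(\phi^J-\phi_0)/\eps\bigr)
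=U_0(x,t,\theta+\phi_1)+O(\eps) .
\end{equation}
The function $R(V,k_0,\om_0)$ is the same translate of $R(Y^J)$, so it is
$O(\eps^{J+1})$.

\begin{lemma}\label{truncation}
If the modulation is analytic, there are $c>0$ and integers $J(\eps)$ such
that, for $J=J(\eps)$, \eqref{V} holds and $R(V,k_0,\om_0)=O(e^{-c/\eps})$.
For each fixed $J$, the functions $V$ attached to $J(\eps)$ and to $J$ differ
by $O(\eps^J)$.
\end{lemma}
\begin{proof}
Regard $\eps$ for a moment as a complex variable. If $\rho$ is small and
$|\eps|\le\rho/J$, the numbers $C^{j+1}j!\,|\eps|^j$ decrease geometrically
for $j\le J$. For large $J$, the function $R(Y^J)$ is then holomorphic and
uniformly bounded on this disc, and it vanishes to order $J+1$ at the centre.
By the Schwarz lemma, it is $O(2^{-J})$ for $|\eps|\le\rho/(2J)$. Take
$J(\eps)=\lfloor\rho/(2\eps)\rfloor$. The other assertions follow from the
geometric decrease.
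\end{proof}

\section{The averaging theorem}

We measure functions on $\T$ by the norm of $X^s$ in the fast variable
$x/\eps$:
$$
\|u\|_s^2=\sum_a\sum_{j\le s+m_a}\frac1\eps\int_\T|(\eps\p_x)^ju^a|^2\,dx .
$$
For $s\ge1$, it dominates the supremum norm uniformly in $\eps$. Fix a
multiple $s\ge2\nu$ of $\nu$. By a solution of \eqref{pde}, we mean one which
is a bounded function of time with values in $X^s$. Here is our main result.

\begin{theorem}\label{main}
Let $Y_0$ be a modulation on $[0,T]$, and let $\eps$ be sufficiently small.
\begin{enumerate}
\item Suppose that the waves of $Y_0$ are strongly stable, and let $J\ge5$.
For every initial value such that $\|u(0)-u^J(0)\|_s\le\eps^J$, the equation
\eqref{pde} has a unique solution on $[0,T]$, and
$$
\sup_{0\le t\le T}\|u(t)-u^J(t)\|_s\lesssim\eps^{J-2} .
$$
\item Suppose that $Y_0$ is analytic. There are a time $T_1>0$ independent of
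$\eps$, and solutions $u$ of \eqref{pde} on $[0,T_1]$, such that for every
$J\ge1$,
$$
\sup_{0\le t\le T_1}\|u(t)-u^J(t)\|_s\lesssim\eps^{J-1/2} .
$$
If moreover $Y_0$ is strictly hyperbolic and its waves are spectrally stable,
we may take $T_1=T$.
\item Conversely, suppose that $Y_0$ is strictly hyperbolic or analytic, and
that the conclusion of \textup{(1)} holds for some $J\ge5$, on some interval
of time independent of $\eps$. Then the waves of $Y_0$ at $t=0$ are
spectrally stable.
\end{enumerate}
\end{theorem}

In cases (1) and (2), it follows that
$$
u(x,t)=U_0\Bigl(x,t,\frac{\phi_0(x,t)}{\eps}+\phi_1(x,t)\Bigr)+O(\eps)
$$
uniformly. In particular, the densities of mass and momentum converge weakly
to the corresponding components of the solution $P(Y_0)$ of the Whitham
equations.

The Whitham equations are strictly hyperbolic on the open set of strongly
stable waves. So every smooth loop of such waves is the initial value of a
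modulation, and (1) applies until this modulation becomes singular or leaves
the set. Propositions \ref{cnoidal} and \ref{examples} supply such loops.
Similarly, if $h$ is analytic, the Cauchy--Kovalevskaya theorem shows that
(2) applies to every analytic loop of non-degenerate waves.

\section{The proof of the main theorem}

We correct an accurate approximate solution by means of linear estimates, a
strategy familiar in nonlinear geometric optics \cite{Gues}. Here $J$ is
either fixed or equal to $J(\eps)$. We write $k$ and $\om$ for $k_0$ and
$\om_0$. The symbols $L$, $A$ and $\hat A$ refer to the family of waves
$U_0(x,t,\theta+\phi_1)$.

\subsection{The phase as a coordinate}
The operator $\eta\,\p_x$ keeps its form under changes of the variable $x$,
provided that $u$ is treated as a density. Put $y=\phi_0(x,t)\in\R/\Z$,
$z=y/\eps$ and $\tau=t/\eps$. Then $\eps\p_x=k\p_z$ and
$\eps\p_t=\p_\tau-\om\p_z$. Using $\p_tk+\p_x\om=0$, we find that
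$$
\frac\eps k(\p_tu-\eta\,\p_xE)
=\p_\tau(u/k)-\eta\,\p_z\bigl(E+\om\eta^{-1}u/k\bigr) .
$$
The norm of Section 5 is uniformly equivalent to that of $X^s$ on the circle
$z\in\R/\eps^{-1}\Z$.

Write $u=u^J+kw$ and $\bD w=(\p_z^jw^a)_{j\le m_a}$. The equation \eqref{pde}
becomes
\begin{equation}\label{nonlinear}
\p_\tau w=\eta\,\p_z\bD^*g'(\bD w)+r ,
\end{equation}
where $r=-k^{-1}R(V,k,\om)|_{\theta=z}$ and, evaluating $h$ on jets,
$$
g(\bD w)=k^{-1}\bigl(h(u^J+kw)-h(u^J)-dh(u^J)(kw)\bigr)
+\half\om\,w\cdot\eta^{-1}w .
$$
The function $g$ is defined on a fixed neighbourhood of $0$ and satisfies the
Legendre condition, and $g'(0)=0$. Its coefficients are functions of
$(y,t,\theta)=(\eps z,\eps\tau,z)$ with bounded derivatives. In particular,
their derivatives with respect to $\tau$ are $O(\eps)$.

Let $\bL=\bD^*g''(0)\bD$ and $\bA=\eta\,\p_z\bL$. We have the exact identity
$\bL\bA+\bA^*\bL=0$. We first study the linear equation
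\begin{equation}\label{linear}
\p_\tau w=\bA w+f .
\end{equation}

\subsection{Linear estimates}
We need an elementary case of the calculus of operator-valued symbols used in
the theory of crystals \cite{GMS}. Let $S$ be a symbol, with parameters
$(y,t)$. If it does not depend on $y$, define
$$
\Op(S)\bigl(e^{i\xi z}v(z)\bigr)=e^{i\xi z}(S_\xi v)(z)
$$
for $\xi\in2\pi\eps\Z$ and $v$ of period $1$. In general, expand
$S=\sum_je^{2\pi ijy}S^{(j)}$, and put
$\Op(S)=\sum_je^{2\pi ij\eps z}\Op(S^{(j)})$. By \eqref{V}, the differential
operators $\bL-\Op(L)$ and $\bA-\Op(A)$ have coefficients which are
$O(\eps)$.

\begin{lemma}\label{calculus}
Between the Sobolev spaces corresponding to those of the symbols, $\Op(S)$ is
uniformly bounded, and
$$
\Op(S)\Op(S')=\Op(SS')+O(\eps),\qquad\Op(S)^*=\Op(S^*)+O(\eps) .
$$
If $S$ is Hermitian and coercive, then $\Re\Op(S)$ is uniformly coercive for
small $\eps$.
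\end{lemma}
\begin{proof}
The subspaces attached to distinct $\xi$ modulo $2\pi$ are orthogonal in
every Sobolev space. This proves boundedness, and the formulas without error,
for symbols independent of $y$. Conjugation by $e^{2\pi i\eps z}$ shifts
$\xi$ by $2\pi\eps$, and so changes such an operator by $O(\eps)$.
Multiplication by $e^{2\pi ij\eps z}$ has norm polynomial in $j$, so
conjugation by it changes the operator by $O(\eps|j|^C)$. As the $S^{(j)}$
decrease rapidly, we may sum the series.

Let $\Lambda$ be the symbol of the positive Fourier multiplier which
identifies the Sobolev space with $L^2$. A coercive symbol equals $S_1^*S_1$,
where $S_1=(\Lambda^{-1}S\Lambda^{-1})^{1/2}\Lambda$ is an invertible symbol.
The last assertion now follows from the others.
\end{proof}

\begin{lemma}\label{growth}
Suppose that $\gamma>\Gamma$ for $0\le t\le T_1$. Then, for
$\tau\le T_1/\eps$, the solutions of \eqref{linear} satisfy
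$$
\|w(\tau)\|_0\lesssim e^{\gamma\tau}\|w(0)\|_0
+\int_0^\tau e^{\gamma(\tau-\tau')}\|f(\tau')\|_0\,d\tau' .
$$
\end{lemma}
\begin{proof}
Take $S=L+K$ from Proposition \ref{symmetrizer}(1), and put
$\bS=\bL+\Re\Op(K)$. As forms on $X^0$, $\bS$ is coercive and
$\p_\tau\bS=O(\eps)$. The operator $\bL$ does not contribute to
$\bS\bA+\bA^*\bS$, and $K$ is smoothing. Hence no derivatives are lost in the
formula
$$
\bS\bA+\bA^*\bS=\Op(SA+A^*S)+O(\eps) .
$$
Since $2\gamma S-SA-A^*S$ is coercive, we obtain, for small $\eps$,
$$
\p_\tau(\bS w,w)\le2\gamma(\bS w,w)+2\Re(\bS w,f) .
$$
The lemma follows by Gronwall's inequality.
\end{proof}

\begin{lemma}\label{stable}
If the waves are strongly stable and $J\ge1$, then for $\tau\le T/\eps$ the
solutions of \eqref{linear} satisfy
$$
\|w(\tau)\|_0\lesssim\frac1\eps\Bigl(\|w(0)\|_0
+\int_0^\tau\|f(\tau')\|_0\,d\tau'\Bigr) .
$$
\end{lemma}
\begin{proof}
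Let $\Phi=k^{-1}\p_\theta V|_{\theta=z}=\Phi_0+O(\eps)$. Differentiating
\eqref{restrict} with respect to $\theta_0$, we find that
\begin{equation}\label{translation}
\p_\tau\Phi-\bA\Phi=k^{-1}\p_\theta R(V,k,\om)=O(\eps^2) .
\end{equation}
Regard $\chi$ and $\chi_1$ as Fourier multipliers in $z$. Define $\psi$ and
$v$ by the linear equations
$$
w=\psi\Phi+v,\qquad\p_\tau\psi=\chi(\ell\cdot v)-(1-\chi)\psi,\qquad\psi(0)=0 .
$$
The spectrum of $\psi$ lies in the support of $\chi$, so $\chi_1\psi=\psi$,
and all the Sobolev norms of $\psi$ are equivalent. Put $\kappa=\p_z\psi$.
Then
$$
\p_\tau\psi=b:=\chi(\ell\cdot v)-\chi_1(1-\chi)\p_z^{-1}\kappa .
$$
There is a differential operator $\bB$, with coefficients of the same type as
those of $\bA$, such that $\bA(\psi\Phi)-\psi\,\bA\Phi=\bB\kappa$. Thus
\begin{align*}
\p_\tau\kappa&=\p_z\chi(\ell\cdot v)-(1-\chi)\kappa ,\\
\p_\tau v&=\bA v+\bB\chi_1\kappa-b\,\Phi+f-\psi\,(\p_\tau\Phi-\bA\Phi) .
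\end{align*}
By \eqref{translation}, the pair $Z=(\kappa,v)$ satisfies an equation
$$
\p_\tau Z=\hat\bA Z+(0,\tilde f),\qquad
\|\tilde f\|_0\lesssim\|f\|_0+\eps^2\|\psi\|_{L^2} .
$$
Compare this with \eqref{extended}, and write $\hat A=((-1)\oplus A)+K_1$.
Lemma \ref{calculus} shows that
$$
\hat\bA=((-1)\oplus\bA)+\Op(K_1)+O(\eps) ,
$$
where the error is bounded on $L^2\oplus X^0$.

Take $\hat S=(1\oplus L)+K_2$ from Proposition \ref{symmetrizer}(2), and put
$\hat\bS=(1\oplus\bL)+\Re\Op(K_2)$. This form is coercive, and
$\p_\tau\hat\bS=O(\eps)$. Since $\bL\bA+\bA^*\bL=0$, and $K_1$ and $K_2$ are
smoothing, we have
$$
\hat\bS\hat\bA+\hat\bA^*\hat\bS=\Op(\hat S\hat A+\hat A^*\hat S)+O(\eps)
=-2\Op(\pi_0)^*\Op(\pi_0)+O(\eps)
$$
as forms on $L^2\oplus X^0$. The norm of $b$ in $L^2$ is bounded by a multiple
of that of $Z$. Hence the energy
$\mathcal E=(\hat\bS Z,Z)+\eps^2\|\psi\|_{L^2}^2$ satisfies
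$$
\p_\tau\mathcal E\le C\eps\,\mathcal E+C\,\mathcal E^{1/2}\|f\|_0 .
$$
We have $\mathcal E(0)\lesssim\|w(0)\|_0^2$ and
$\|w\|_0\lesssim\eps^{-1}\mathcal E^{1/2}$, so Gronwall's inequality completes
the proof.
\end{proof}

\subsection{The nonlinear equation}
The nonlinear terms of \eqref{nonlinear} contain $\nu$ derivatives. We recover
them by differentiating in time, as Dafermos and Hrusa \cite{DH} do for
quasilinear wave equations. Write $s=\nu l$, so that $l\ge2$.

\begin{lemma}\label{bootstrap}
Suppose that, for some number $\Lambda\ge1/\eps$ and all $\tau\le T_1/\eps$,
the solutions of \eqref{linear} satisfy
$$
\|w(\tau)\|_0\le\Lambda\Bigl(\|w(0)\|_0+\sup_{[0,\tau]}\|f\|_0\Bigr) .
$$
Given an initial value for \eqref{nonlinear}, put
$\delta=\|w(0)\|_s+\sup_\tau\sum_{j\le l}\|\p_\tau^jr\|_s$. There is $c>0$,
independent of $\eps$ and $\Lambda$, such that if $\delta\le c\Lambda^{-2}$,
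then \eqref{nonlinear} has a unique solution for $\tau\le T_1/\eps$, and
$\|w\|_s\lesssim\Lambda\delta$.
\end{lemma}
\begin{proof}
1) \emph{Truncation.} Apply to the initial value and to the right-hand side of
\eqref{nonlinear} the projection $\Pi$ onto frequencies at most $K$. This gives
an ordinary differential equation. The projection commutes with $\eta\p_z$ and
with Fourier multipliers. Hence $\Pi\eta\p_z$ is skew-adjoint, and the proof of
\eqref{elliptic} applies to $\Pi\bA$ on the range of $\Pi$, uniformly in $K$.
We omit $\Pi$ from the formulas of steps 2 and 3.

Put $w_j=\p_\tau^jw$ and $M=\sum_{j\le l}\|w_j\|_{\nu(l-j)}$. The operator
$\eta\p_z\bD^*$ maps $H^{\sigma+\nu}$ to $X^\sigma$, and $H^\sigma$ is an
algebra for $\sigma\ge1$, uniformly in $\eps$. By induction on $j$, the
equation gives $M\lesssim\|w\|_s+\delta$ whenever the right-hand side is small.
In particular $M(0)\lesssim\delta$. We work on the largest initial interval on
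which $M\le\eps$.

2) \emph{The highest energy.} Let $\bL_w=\bD^*g''(\bD w)\bD$. For $1\le j\le l$
we have
$$
w_{j+1}=\eta\,\p_z\bL_ww_j+f_j .
$$
Here $f_j-\p_\tau^jr$ is the image under $\eta\p_z\bD^*$ of a sum of terms
$$
(\p_\tau^{i_0}g^{(q+1)})(\bD w)\,(\bD w_{i_1},\dots,\bD w_{i_q}) ,
$$
with $i_0+\dots+i_q=j$ and $1\le i_1,\dots,i_q<j$. All the arguments lie in the
algebra $H^{\nu(l-j+1)}$. In each term, either $i_0>0$, which gives a factor
$\eps$, or $q\ge2$. When $q=0$, we also use $g'(0)=0$. Thus
$\|f_j\|_{\nu(l-j)}\lesssim\eps M+\delta$.

Let $\mathcal E=(\bL_ww_l,w_l)$. The form $\p_\tau\bL_w$ is $O(\eps+M)$ on
$X^0$, because $l\ge2$. Since $\eta\p_z$ is skew-adjoint,
\begin{equation}\label{top}
|\p_\tau\mathcal E|\lesssim\eps M^2+\delta M\lesssim\eps M^2+\delta^2/\eps .
\end{equation}

3) \emph{Coercivity.} For $0\le j<l$, the same estimates show that
$w_{j+1}-\bA w_j$ is $O(\eps M+\delta)$ in $X^{\nu(l-j-1)}$. Hence
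$w_l-\bA^lw$ is $O(\eps M+\delta)$ in $X^0$. Using \eqref{elliptic} $l$ times,
we get
\begin{align*}
\|w\|_s&\lesssim\|w_l\|_0+\|w\|_{s-1}+\eps M+\delta ,\\
\|w_l\|_{-1}&\lesssim\|w\|_{s-1}+\eps M+\delta .
\end{align*}
Apply \eqref{garding} to $\bL_w$ and $w_l$, and interpolate $\|w\|_{s-1}$
between $\|w\|_s$ and $\|w\|_0$. This gives, with $c'>0$,
\begin{equation}\label{coercive}
c'M^2\le\mathcal E+C(\|w\|_0^2+\delta^2) .
\end{equation}

4) \emph{Conclusion.} The function $w$ solves \eqref{linear} with
$\|f\|_0\lesssim\delta+M^2+M/K$, the last term coming from the truncation. Let
$\bar M(\tau)$ be the supremum of $M$ on $[0,\tau]$. The hypothesis, together
with \eqref{top}, \eqref{coercive} and Gronwall's inequality, gives
$$
\bar M\le C\Lambda(\delta+\bar M^2+\bar M/K) .
$$
If $K\ge4C\Lambda$ and $c$ is small, it follows by continuity that
$\bar M\le2C\Lambda\delta<\eps$. Hence the truncated solution exists, with this
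bound, up to $\tau=T_1/\eps$. For fixed $\eps$, these solutions are bounded in
$X^s$, and their time derivatives in $X^{s-\nu}$. A subsequence converges as
$K\to\infty$, uniformly with values in $X^{s-1}$, to a solution of
\eqref{nonlinear} with the same bound.

The difference $v$ of two solutions which agree at some time satisfies, near
that time, $\p_\tau v=\eta\p_z\bar\bL v$, where $\bar\bL$ is the average of
$\bL_w$ over the segment joining them. For large $C$, the form
$(\bar\bL v,v)+C\|v\|_{-\nu}^2$ is coercive on $X^0$, and its time derivative is
$O(\|v\|_0^2)$. This proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1) By Lemma \ref{stable}, we may take $\Lambda=C\eps^{-2}$ in Lemma
\ref{bootstrap}. The circle has length $1/\eps$, so the norms of $r$ are
$O(\eps^{J+1/2})$, and $\delta\lesssim\eps^J$. As $J\ge5$, the condition
$\delta\le c\Lambda^{-2}$ holds for small $\eps$, and
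$\|w\|_s\lesssim\eps^{J-2}$.

2) Take $J=J(\eps)$ and $w(0)=0$. With $c$ as in Lemma \ref{truncation}, we
have $\delta\lesssim\eps^{-1/2}e^{-c/\eps}$. Choose $\gamma>\max\Gamma$ and
$T_1\le T_0$ such that $2\gamma T_1<c$. If the modulation is strictly
hyperbolic and $\Gamma=0$, this can be done with $T_1=T$. By Lemma
\ref{growth}, we may take $\Lambda=C\eps^{-1}e^{\gamma T_1/\eps}$, so that
$\Lambda^2\delta\to0$. Lemma \ref{bootstrap} gives a solution which is
exponentially close to $u^{J(\eps)}$. The last assertion of Lemma
\ref{truncation} now gives the estimate for each fixed $J$.

3) Suppose that the maximum $\Gamma_0$ of the growth rate at $t=0$ is positive.
Let it be attained at $y=y_0$, by an eigenvalue $\lambda$ of $A_\xi$ with
eigenfunction $v$. Let $\beta$ be a non-zero bump function, and put
$$
\tilde w=a\,e^{\lambda\tau+i\xi z}\,v(z)\,
\beta\bigl(\eps^{1/2}(z-y_0/\eps)\bigr) .
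$$
Choose $a\in\C$ so that $\|k\tilde w(0)\|_s$ is a small fixed multiple of
$\eps^J$. All the Sobolev norms of $\tilde w$ are then comparable to
$\eps^Je^{\Gamma_0\tau}$. Define $\tau_1$ by $e^{\Gamma_0\tau_1}=\eps^{-3}$.
Multiplying $a$ by $i$ if necessary, we have
$\|\Re\tilde w(\tau_1)\|_0\gtrsim\eps^{J-3}$.

Use $u^{2J}$ as the approximate solution in \eqref{nonlinear}, and take
$w(0)=\Re\tilde w(0)$. The norm of $u^{2J}-u^J$ is $O(\eps^{J-1/2})$, and at
$t=0$ it is $O(\eps^{J+1/2})$. The conclusion of (1) therefore applies, and
gives $\|w\|_s\lesssim\eps^{J-2}$. Thus $w$ solves \eqref{linear} with
$\|f\|_0\lesssim\eps^{2J-4}\le\eps^{J+1}$.

For $\tau\le\tau_1$, on the support of $\tilde w$, the coefficients of $\bA$
differ from those of $A$ at $(y_0,0)$ by $O(\eps^{1/2})$. The derivatives of the
cutoff are of the same size. Hence
$\|(\p_\tau-\bA)\tilde w\|_0\lesssim\eps^{J+1/2}e^{\Gamma_0\tau}$. Since
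$\Gamma$ is continuous, Lemma \ref{growth} holds with
$\gamma=\frac{13}{12}\Gamma_0$ on a short interval of $t$ independent of
$\eps$. It gives
$$
\|(w-\Re\tilde w)(\tau_1)\|_0\lesssim\eps^{J+1/2}e^{\gamma\tau_1}
=\eps^{J-3+1/4} .
$$
Therefore $\|w(\tau_1)\|_0\gtrsim\eps^{J-3}$, which contradicts the bound
$\|w\|_s\lesssim\eps^{J-2}$.
\end{proof}

\end{document}
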